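\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cJ}{{\mathcal{J}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cP}{{\mathcal{P}}}
\DeclareMathOperator{\osc}{osc}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Limit periodicity for real Julia sets]{Contraction of the renormalization of Jacobi matrices and limit periodicity for all real Cantor Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Peherstorfer, Volberg and Yuditskii showed that the renormalization of Jacobi matrices by a polynomial with a real Julia set is a contraction if the critical values are large enough. We prove that its iterates contract exponentially for every expanding polynomial. The constants do not depend on the degree, and the polynomial may change from step to step. This solves Bellissard's problem on limit periodicity. We then remove hyperbolicity altogether: the Jacobi matrix of the balanced measure on a real polynomial Julia set is limit periodic if and only if that set is not an interval. We also disprove two conjectures on the other branches of the renormalization.
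\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a polynomial of degree $d\ge2$ with a real Julia set $E$. Let $\omega$ be its balanced measure, which is also the equilibrium measure of $E$ \cite{Br}. The polynomials orthonormal with respect to $\omega$ define a one-sided Jacobi matrix $J_\omega$. A Jacobi matrix is called \emph{limit periodic} if its coefficient sequences are uniform limits of periodic ones.

Normalize the convex hull of $E$ to be $[-1,1]$. Then $T$ is real and all roots of $T\pm1$ lie in $[-1,1]$. Hence the full complex preimage satisfies
\begin{equation}\label{adm}
T^{-1}([-1,1])\subset[-1,1].
\end{equation}
We call any real polynomial of degree at least two with this property \emph{admissible}. Its set $\cC$ of critical points consists of $d-1$ distinct points of $(-1,1)$, and $|T(c)|\ge1$, $T(c)T''(c)<0$ for $c\in\cC$. Put
$$
a(T)=\min_{c\in\cC}|T(c)|.
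$$
We say that $T$ is \emph{expanding} (hyperbolic) if $a(T)>1$.

Let $\cJ$ be the convex set of two-sided Jacobi matrices
$$
J|k\rangle=p_k|k-1\rangle+q_k|k\rangle+p_{k+1}|k+1\rangle,\qquad p_k\ge0,\quad \|J\|\le1.
$$
For expanding $T$, Peherstorfer, Volberg and Yuditskii \cite{PVY} constructed a distinguished solution $J=R_T\tilde J$ of the Renormalization Equation
\begin{equation}\label{RE}
V^*(z-J)^{-1}V=(T(z)-\tilde J)^{-1}T'(z)/d,\qquad V|k\rangle=|dk\rangle.
\end{equation}
(If the leading coefficient of $T$ is negative, $V$ carries the factor $(-1)^k$.) We recall the construction in Section 2. The main theorem of \cite{PVY} states that $R_T:\cJ\to\cJ$ is a contraction when $a(T)\ge10$. Our main theorem covers the whole expanding range.

\begin{theorem}\label{main}
For every $a>1$ there are $C<\infty$ and $\kappa<1$, depending only on $a$, with the following property. If $T_1,\dots,T_n$ are admissible polynomials of arbitrary degrees and $a(T_j)\ge a$, then
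$$
\|R_{T_1}\cdots R_{T_n}\tilde J_0-R_{T_1}\cdots R_{T_n}\tilde J_1\|\le C\kappa^n\|\tilde J_0-\tilde J_1\|,\qquad \tilde J_0,\tilde J_1\in\cJ.
$$
\end{theorem}

\begin{corollary}\label{cor}
Let $T_1,T_2,\dots$ be admissible, with $a(T_j)\ge a>1$ and $\deg T_j=d_j$. Then $R_{T_1}\cdots R_{T_n}\tilde J$ converges in norm to a matrix $J$ that does not depend on $\tilde J$. For every $n$, $J$ lies within $2C\kappa^n$ of a matrix of period $d_1\cdots d_n$. If all $T_j$ equal $T$, then $p_0=0$ and the right half of $J$ is $J_\omega$. In particular, $J_\omega$ is limit periodic for every expanding $T$.
\end{corollary}

Indeed, the images of $\cJ$ under $R_{T_1}\cdots R_{T_n}$ are nested and have diameter at most $2C\kappa^n$, and the image of the zero matrix has period $d_1\cdots d_n$. For the assertion on $J_\omega$, start from $\tilde J=0\oplus J_\omega$ and apply Lemma \ref{pull} below.

A real Julia set can be a Cantor set although $T$ is not expanding. An example is $T=2Q^2-1$, where $Q=\rho(z^2-1)+1$ and $\rho>2$. For such polynomials the estimate of Theorem \ref{main} fails (see Section 5). Limit periodicity nevertheless holds. Write $\bbZ_d=\varprojlim\bbZ/d^n\bbZ$.

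\begin{theorem}\label{all}
Let $T$ be any polynomial of degree $d\ge2$ with a real Julia set $E$. Then $J_\omega$ is limit periodic if and only if $E$ is not an interval. In that case its coefficients extend to continuous functions on $\bbZ_d$, and the hull of the resulting two-sided matrix is $\bbZ_d$.
\end{theorem}

\noindent{\bf Remarks.} 1) Limit periodicity of $J_\omega$ for all expanding $T$ is the problem attributed to Bellissard in \cite{PVY}. It was known for $z^2-\lambda$ with $\lambda>3$ and for strongly rescaled Chebyshev polynomials \cite{BBM,BGH}, and for sufficiently large critical values \cite{PVY}; the latter paper also credits the thesis \cite{H}. For general expanding $T$ there is a Lipschitz estimate without decay (see \cite{VY} and the account in \cite{PVY}), and approximate periodicity along a restricted set of indices \cite[Theorem 1.2]{BGVY}. The paper \cite{BGVY} lists even the quadratic case $\lambda>2$ as open, and the general problem is still described as open in \cite{EKLY}. Theorem \ref{main}, applied to multiples of the identity, also proves \cite[Conjecture 1.1]{BGVY}.

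\smallskip
2) In \cite{BGVY,PVY} the extremal property of orthogonal polynomials is used to compare coefficients after one step. We apply it to the half-line resolvent function instead. The renormalization then becomes a monotone homogeneous map on positive functions (Lemma \ref{var}), and its derivative is a Markov operator. This makes two classical tools available: two-norm estimates of Doeblin--Fortet type \cite{DF} and Hilbert's projective metric \cite{Bi}. A related positivity, for Ruelle operators acting on rational functions with poles on the critical orbit, was used for quadratic $T$ in \cite{ELY}; compare \cite{LSY}.

\section{Renormalization equation}

Let $T(z)=\ell z^d+\dots$ be admissible. We have $|T(\pm1)|\ge1$, and all zeros of $T$ lie in $(-1,1)$. Comparing the linear factors of $T$ at $z$ and at $\pm1$, we get
\begin{equation}\label{grow}
|T(z)|\ge(|z|+1)^2/4\ge|z|,\qquad z\in\bbR,\ |z|\ge1.
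\end{equation}
In particular, $a(T_2\circ T_1)\ge\min\{a(T_1),a(T_2)\}$.

For $J\in\cJ$, let $J_{\le k}$ be its compression to the sites $\le k$, and define $t_k$ by
$$
1/t_k(z)=\langle k|(z-J_{\le k})^{-1}|k\rangle.
$$
For real $z$ with $|z|>1$,
\begin{equation}\label{ric}
t_k(z)=z-q_k-\frac{p_k^2}{t_{k-1}(z)},\qquad |t_k(z)-z|\le1,\qquad \frac{t_k(z)}z>0.
\end{equation}
If $J=J(\mu)$ is the one-sided matrix of a measure $\mu$ with infinite support in $[-1,1]$, then $t_k=\pi_{k+1}/\pi_k$, where $\pi_k$ are the monic orthogonal polynomials. In this case \eqref{ric} holds also at $z=\pm1$ (with $p_0=0$). Objects attached to $\tilde J$ carry a tilde.

We now define $J=R_T\tilde J$. Either $T$ is expanding and $\tilde J\in\cJ$, or $T$ is merely admissible and $\tilde J=J(\tilde\mu)$. For each $s$ let $w_s$ be the positive measure on $\cC$ with masses
\begin{equation}\label{w}
w_s(c)=-\frac{d\,\tilde t_s(T(c))}{T''(c)}.
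\end{equation}
The number $p_{ds+1}>0$ and the block $B_s$ of $J$ on the sites $ds+1,\dots,ds+d-1$ are determined by
\begin{equation}\label{block}
p_{ds+1}^2\langle ds+1|(z-B_s)^{-1}|ds+1\rangle=\int\frac{dw_s(x)}{z-x}.
\end{equation}
The entry $q_{ds}$ is the mean of the zeros of $T$, and $p_{ds+d}$ is determined by
\begin{equation}\label{prod}
|\ell|\,p_{ds+1}\cdots p_{ds+d}=\tilde p_{s+1}.
\end{equation}
This is the solution $J(\delta_-,\tilde J)$ of \cite[Theorem 2.2]{PVY}, written for a polynomial that need not be monic.

Define the measure $T^*\tilde\mu$ by
$$
\int f\,d(T^*\tilde\mu)=\int\frac1d\sum_{T(x)=y}f(x)\,d\tilde\mu(y).
$$
Thus $T^*\omega=\omega$. The next lemma is essentially known \cite{BGH,GVA,BGVY,PVY}. We prove it in the form we need.

\begin{lemma}\label{pull}
We have $R_TJ(\tilde\mu)=J(T^*\tilde\mu)$. For expanding polynomials, $R_T$ maps $\cJ$ into $\cJ$ and $R_{T_1}R_{T_2}=R_{T_2\circ T_1}$. In both settings
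\begin{equation}\label{t0}
t_{ds}(z)=\frac{d\,\tilde t_s(T(z))}{T'(z)}+\int\frac{dw_s(x)}{z-x}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=T^*\tilde\mu$ and $J=J(\mu)$. Put $\psi_k(z)=\int\pi_k(x)(z-x)^{-1}d\mu(x)$ and $h_k=\int\pi_k^2\,d\mu$. Since $\sum_{T(x)=y}(z-x)^{-1}=T'(z)/(T(z)-y)$, the Cauchy transform of $(\tilde\pi_s\circ T)\mu$ equals $(T'/d)\,\tilde\psi_s\circ T=O(z^{-ds-1})$. Hence
$$
\pi_{ds}=\ell^{-s}\tilde\pi_s\circ T,\qquad \psi_{ds}=\ell^{-s}(T'/d)\,\tilde\psi_s\circ T,\qquad h_{ds}=\ell^{-2s}\tilde h_s.
$$
This gives \eqref{prod}. It also gives the value of $q_{ds}=h_{ds}^{-1}\int x\pi_{ds}^2\,d\mu$, because the mean of the roots of $T-y$ does not depend on $y$.

Let $D=\det(z-B_s)$, and let $D_1$ be the same determinant with the first row and column removed. The three-term recurrence yields
\begin{equation}\label{three}
\pi_{ds+d}=D\pi_{ds+1}-p_{ds+1}^2D_1\pi_{ds},
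\end{equation}
and the same relation for $\psi$. The Wronskian identity $\pi_{k+1}\psi_k-\pi_k\psi_{k+1}=h_k$ now gives
$$
h_{ds}D=\pi_{ds+d}\psi_{ds}-\pi_{ds}\psi_{ds+d}=\ell^{-2s-1}\tilde h_sT'/d.
$$
So $D=T'/(d\ell)$. At $c\in\cC$, \eqref{three} reads $p_{ds+1}^2D_1(c)=-\tilde t_s(T(c))/\ell$. Thus $p_{ds+1}^2D_1/D$ has the residues \eqref{w}, which is \eqref{block}. Dividing \eqref{three} by $D\pi_{ds}$, we get \eqref{t0}. The chain rule for one-sided matrices follows from $T_1^*T_2^*=(T_2\circ T_1)^*$.

Any $\tilde J\in\cJ$ is an entrywise limit of one-sided matrices of norm at most one with positive off-diagonal entries. For example, compress $(1-\frac1n)\tilde J+\frac1{2n}(S+S^*)$ to the sites $\ge-n$, where $S$ is the shift. For $|z|>1$ the values $\tilde t_s(z)$ converge along such a sequence. So, for expanding polynomials, all assertions pass to the limit.
\end{proof}

Fix $s$ and write $w=w_s$. For $0\le i\le d-1$ put $H_i=p_{ds+1}^2\cdots p_{ds+i}^2$, with $H_0=1$. Let $Q_i$ be the characteristic polynomial of the leading $i\times i$ part of $B_s$, with $Q_0=1$ and $Q_{-1}=0$. These are the monic orthogonal polynomials of $w$. The last one, $Q_{d-1}$, vanishes on $\cC$, and
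\begin{equation}\label{H}
H_i=\int Q_{i-1}^2\,dw=\min_{Q=x^{i-1}+\dots}\int Q^2\,dw,\qquad 1\le i\le d-1.
\end{equation}
For real $z$ with $|z|>1$ (or $|z|\ge1$ in the one-sided setting), let $\nu_z$ be the measure on the $d$ points $\{z\}\cup\cC$ with masses
\begin{equation}\label{nu}
\nu_z(z)=\frac{d\,\tilde t_s(T(z))}{T'(z)},\qquad \nu_z(c)=\frac{w(c)}{z-c}.
\end{equation}
All these masses have the sign of $z$. The measure $\nu_z$ is a Geronimus transform of $w$, that is, $(z-x)\,d\nu_z=dw$. Both of our theorems rest on the following formula.

\begin{lemma}\label{var}
For $0\le i\le d-1$,
\begin{equation}\label{key}
H_i\,|t_{ds+i}(z)|=\min_{P=x^i+\dots}\int P^2\,d|\nu_z|.
\end{equation}
The minimum is attained at $P_z=Q_i-t_{ds+i}(z)Q_{i-1}$.
\end{lemma}

\begin{proof}
We drop $ds$ from the indices. Put $I_j=\int Q_j\,d\nu_z$. By \eqref{t0}, $I_0=t_0(z)$, which settles the case $i=0$. The recurrence for the $Q_j$ gives
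$$
I_{j+1}=(z-q_{j+1})I_j-p_{j+1}^2I_{j-1}-\int Q_j\,dw.
$$
The last integral equals $p_1^2$ for $j=0$ and vanishes for $j\ge1$. By \eqref{ric} and induction, $I_j=t_0(z)\cdots t_j(z)$.

Let $i\ge1$. Then $\int P_z\,d\nu_z=0$. Also $\int P_z(z-x)Q\,d\nu_z=\int P_zQ\,dw=0$ whenever $\deg Q\le i-2$. So $P_z$ is the monic orthogonal polynomial of degree $i$ for $\nu_z$. Finally,
$$
\int P_z^2\,d\nu_z=\int P_z(x-z)Q_{i-1}\,d\nu_z=-\int P_zQ_{i-1}\,dw=t_i(z)H_i.\qedhere
$$
\end{proof}

\section{Proof of the main theorem}

In this section $a(T)\ge a>1$, and constants depend only on $a$. Put
$$
Y=\{z\in\bbR:|z|\ge a\}\cup\{\infty\},\qquad \theta=\frac{a-1}{a+1}.
$$
The set $Y$ contains the critical values, and $T(Y)\subset Y$. Fix $s$ and $i$, and write $t(z)=t_{ds+i}(z)$. By Lemma \ref{var}, for finite $z\in Y$ the formula
$$
\Pi_z(x)=\frac{\nu_z(x)P_z(x)^2}{H_i\,t(z)},\qquad x\in\{z\}\cup\cC,
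$$
defines a probability measure. For $i\ge1$ let $\Pi_\infty(c)=w(c)Q_{i-1}(c)^2/H_i$, $c\in\cC$. For $i=0$ let $\Pi_\infty$ be the unit mass at $\infty$. The key point is that any two of these measures overlap, once their atoms outside $\cC$ are identified.

\begin{lemma}\label{doeb}
Let $\gamma=\theta^6/8$. There is a constant $C_1$ such that, for all finite $y,z\in Y$,
\begin{gather}
\min\{\Pi_y(y),\Pi_z(z)\}+\sum_{c\in\cC}\min\{\Pi_y(c),\Pi_z(c)\}\ge\gamma,\label{over}\\
\sum_{c\in\cC}|\Pi_z(c)-\Pi_\infty(c)|\le C_1/|z|.\label{tv}
\end{gather}
\end{lemma}

\begin{proof}
The number $d\,T(z)/T'(z)$ is the harmonic mean of the differences $z-x$ over the zeros $x$ of $T$. So its modulus is at least $|z|-1$. Together with \eqref{ric} this gives
\begin{equation}\label{el}
\theta\le\frac{t(z)}{z-c}\le\frac1\theta,\qquad \frac{\nu_z(z)}{t(z)}\ge\theta^2.
\end{equation}
The total mass of $w$ is $p_{ds+1}^2\le1$. If $i=0$, then $\Pi_z(z)\ge\theta^2$ and $\sum_c\Pi_z(c)\le(|z|-1)^{-2}$, and both claims follow.

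Let $i\ge1$. Norms below are those of $L^2(w)$. Put $u=Q_{i-1}/\sqrt{H_i}$ and $v=Q_i/\sqrt{H_i}$. Then $\|u\|=1$. Also $\|v\|\le1$, since this norm is $p_{ds+i+1}$ or, for $i=d-1$, zero. Put
$$
\varphi_z=-\frac{P_z}{t(z)\sqrt{H_i}}=u-\frac v{t(z)}.
$$
Then $\|\varphi_z\|\le1/\theta$, $\|\varphi_z-u\|\le(|z|-1)^{-1}$, and
\begin{equation}\label{Pi}
\Pi_z(c)=\frac{t(z)}{z-c}\,\varphi_z(c)^2w(c),\qquad \Pi_\infty(c)=u(c)^2w(c).
\end{equation}
Since $|t(z)/(z-c)-1|\le2/(|z|-1)$, we obtain \eqref{tv}.

In proving \eqref{over} we may assume, by symmetry, that $\Pi_z(z)\le\theta^6/4$; if both atoms are larger, there is nothing to prove. The polynomial $(P_z(z)-P_z(x))/(z-x)$ is monic of degree $i-1$. Hence its integral against $\varphi_y\,dw$ equals $\sqrt{H_i}$. In other words,
$$
1=\int\frac{t(z)}{z-x}\,\varphi_z\varphi_y\,dw+\frac{P_z(z)}{\sqrt{H_i}}\int\frac{\varphi_y}{z-x}\,dw.
$$
By \eqref{el}, $|P_z(z)|/\sqrt{H_i}\le\theta^{-1}\Pi_z(z)^{1/2}\le\theta^2/2$. The last integral is at most $\|\varphi_y\|/(a-1)\le\theta^{-2}$ in modulus. So the first term is at least $1/2$, and $\int|\varphi_y\varphi_z|\,dw\ge\theta/2$. By the Cauchy--Schwarz inequality,
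$$
\frac{\theta^2}4\le\int\min\{\varphi_y^2,\varphi_z^2\}\,dw\int\max\{\varphi_y^2,\varphi_z^2\}\,dw\le\frac2{\theta^2}\int\min\{\varphi_y^2,\varphi_z^2\}\,dw.
$$
Now \eqref{el} and \eqref{Pi} show that the sum in \eqref{over} is at least $\theta^5/8$.
\end{proof}

For a real function $f$ on $Y$ put $\osc f=\sup f-\inf f$ and
$$
[f]=\sup_{z\ne\infty}|z|\,|f(z)-f(\infty)|,\qquad \|f\|_*=\osc f+\beta[f],\qquad \beta=\frac\gamma{2C_1}.
$$
Define the Markov operator $(\cP f)(z)=\sum_x\Pi_z(x)f(T(x))$.

\begin{lemma}\label{contr}
We have $\|\cP f\|_*\le C\|f\|_*$. If $|T(z)|\ge(2+4/\beta)|z|$ on $Y$, then $\|\cP f\|_*\le(1-\gamma/2)\|f\|_*$.
\end{lemma}

\begin{proof}
Suppose that $|T(z)|\ge\Lambda|z|$ on $Y$. By \eqref{grow}, $\Lambda=1$ is always allowed. Subtracting a constant, we may assume that $f(\infty)=0$. Then $|f(T(z))|\le[f]/(\Lambda|z|)$, and \eqref{tv} gives
$$
[\cP f]\le C_1\osc f+[f]/\Lambda.
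$$
Replacing $f(T(z))$ by $f(\infty)$ changes $(\cP f)(z)$ by at most $[f]/\Lambda$. After this replacement we are averaging over the fixed set $\cC\cup\{\infty\}$, so \eqref{over} gives
$$
\osc\cP f\le(1-\gamma)\osc f+2[f]/\Lambda.
$$
Therefore $\|\cP f\|_*\le(1-\gamma/2)\osc f+(2+\beta)[f]/\Lambda$, and both claims follow.
\end{proof}

We also need the entries that join consecutive blocks to be small. For the iterates of one polynomial this is shown in \cite[Section 3.2]{BGVY} by means of the Ruelle operator. The next lemma is uniform in the polynomials.

\begin{lemma}\label{small}
Let $U=T_m\circ\dots\circ T_1$, where $a(T_j)\ge a$. Let $N$ be the degree and $\ell$ the leading coefficient of $U$. For every block of $R_U\tilde J$, the number $\chi=(\ell^2H_{N-1})^{-1/2}$ satisfies $\chi\le C(b/a)^m$, where $b=2\sqrt a-1<a$.
\end{lemma}

\begin{proof}
Let $D=U'/(N\ell)$, and let $c$ run over the critical points of $U$. The only constraint on the values of a monic polynomial $Q$ of degree $N-2$ at these points is $\sum_cQ(c)/D'(c)=1$. So \eqref{H} gives $1/H_{N-1}=\sum_c1/(w(c)D'(c)^2)$. Hence
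$$
\chi^2=\sum_c\frac N{|\tilde t_s(U(c))U''(c)|}\le\frac1\theta\sum_c\frac N{|U(c)U''(c)|}=\frac N\theta\sum_{U(x)=0}\frac1{U'(x)^2}.
$$
The last equality holds because the residues of $1/(UU')$ sum to zero. It remains to show that $|U'(x)|\ge N(a/b)^m$ at the zeros of $U$.

Let $T$ be one of the $T_j$, of degree $d$. The set $K=T^{-1}([-a,a])$ is real because $a(T)\ge a$, and $K\subset[-b,b]$ by \eqref{grow}. Its equilibrium density is $|T'|/(\pi d\sqrt{a^2-T^2})$. By the monotonicity of harmonic measure with respect to the domain, this density is at least the equilibrium density of $[-b,b]$. Thus, when $|T(x)|<a$,
$$
\frac{|T'(x)|}{\sqrt{a^2-T(x)^2}}\ge\frac d{\sqrt{b^2-x^2}}\ge\frac ab\,\frac d{\sqrt{a^2-x^2}}.
$$
Multiplying these inequalities along the orbit of a zero of $U$ gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Delta=\|\tilde J_1-\tilde J_0\|$. For $0\le\tau\le1$ define
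$$
J^{(n)}=(1-\tau)\tilde J_0+\tau\tilde J_1,\qquad J^{(m-1)}=R_{T_m}J^{(m)},\qquad J=J^{(0)}.
$$
By \eqref{ric}--\eqref{t0}, all entries and all values $t^{(m)}_k(z)$ are smooth in $\tau$. A dot denotes $\partial_\tau$. It suffices to bound $|\dot p_k|$ and $|\dot q_k|$ for $J$ by $C\kappa^n\Delta$. Put
$$
f_k^{(m)}(z)=\partial_\tau\log|t_k^{(m)}(z)|,\qquad f_k^{(m)}(\infty)=0.
$$
The resolvent identity gives $|f^{(n)}_k(z)|\le\Delta(|z|+1)/(|z|-1)^2$. Hence $\|f_k^{(n)}\|_*\le C\Delta$.

Consider one renormalization step, and let $\tilde f_s$ and $f_k$ be these functions before and after it. By \eqref{w} and \eqref{nu}, $\dot\nu_z(x)=\nu_z(x)\tilde f_s(T(x))$. We differentiate \eqref{H} and \eqref{key}. The derivative of the extremal polynomial has lower degree, so by orthogonality it does not contribute. We obtain
\begin{equation}\label{lin}
\partial_\tau\log H_i=(\cP\tilde f_s)(\infty),\qquad f_{ds+i}=\cP\tilde f_s-(\cP\tilde f_s)(\infty).
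\end{equation}

By \eqref{grow}, $|T_j(z)|\ge\frac{(a+1)^2}{4a}|z|$ on $Y$, and this factor exceeds one. So there is $r=r(a)$ such that any composition of $r$ of the $T_j$ satisfies the condition of Lemma \ref{contr}. Using the chain rule, split the passage from level $n$ to level $m$ into groups of $r$ steps and at most one shorter group. Lemma \ref{contr} and \eqref{lin} give
\begin{equation}\label{decay}
\sup_k\|f_k^{(m)}\|_*\le C\kappa^{n-m}\Delta,\qquad \kappa:=\max\{(1-\gamma/2)^{1/r},\,b/a\}<1.
\end{equation}
Differentiating \eqref{ric} and letting $z\to\infty$, we find $\dot q_k=-\lim zf_k^{(0)}(z)$. Thus $|\dot q_k|\le C\kappa^n\Delta$.

To estimate $\dot p_k$, let $d_j=\deg T_j$ and write $k=d_1\cdots d_m\,l$ with $m\le n$ as large as possible. We claim that
\begin{equation}\label{pm}
|\dot p_l^{(m)}|\le C\kappa^{n-m}\Delta.
\end{equation}
This is clear for $m=n$. If $m<n$, then $l=d_{m+1}s+i$ with $1\le i<d_{m+1}$, and $(p_l^{(m)})^2=H_i/H_{i-1}$ for the corresponding block. By \eqref{lin}, the logarithmic derivatives of $H_i$ and $H_{i-1}$ are bounded by $\sup|f_s^{(m+1)}|$. Now \eqref{pm} follows from \eqref{decay} and $p_l^{(m)}\le1$.

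If $m=0$, we are done. Otherwise apply \eqref{prod} to $U=T_m\circ\dots\circ T_1$. It gives $p_k=\chi p_l^{(m)}$, with $\chi$ as in Lemma \ref{small}. By \eqref{lin} and \eqref{decay}, $|\dot\chi|\le C\chi\kappa^{n-m}\Delta$. Hence $|\dot p_k|\le C\chi\kappa^{n-m}\Delta\le C\kappa^n\Delta$.
\end{proof}

\section{Proof of Theorem \ref{all}}

If $E=[-1,1]$, then $\omega$ is the arcsine measure. So $p_1=1/\sqrt2$ and $p_k=1/2$ for $k\ge2$, and this sequence is not limit periodic.

Assume from now on that $E\ne[-1,1]$. Then some critical point $c_*$ has $|T(c_*)|>1$, since otherwise $T^{-1}([-1,1])=[-1,1]$. Note also that $T(\{\pm1\})\subset\{\pm1\}$. Let $a>1$ be the least modulus of a critical value outside $[-1,1]$, and define $Y$ as in Section 3. Let $X_0$ be the set of those of the points $\pm1$ that lie on the forward orbit of a critical point. The compact set $X=Y\cup X_0$ contains all critical values, and $T(X)\subset X$.

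\subsection{The space of states}
For the matrix $J_\omega=R_TJ_\omega$ put $G_k(z)=t_k(z)/z$ on $X$, with $G_k(\infty)=1$. Then
\begin{equation}\label{mom}
\frac1{G_k(z)}=\int\frac{d\sigma_k(x)}{1-x/z},
\end{equation}
where $\sigma_k$ is a probability measure on $(-1,1)$ with mean $q_k$ and variance $p_k^2$. Hence $0<G_k\le2$ on $X$. On $Y$ the functions $G_k$ are equicontinuous and uniformly bounded below. On $X_0$ they need not be bounded below, and this is the new difficulty.

By \eqref{H} and \eqref{key}, $H_iG_{ds+i}=\Phi_iG_s$ for $0\le i\le d-1$, where
\begin{equation}\label{Phi}
(\Phi_iG)(z)=\min_P\sum_x W(z,x)\,G(T(x))\,P(x)^2.
\end{equation}
The coefficients $W(z,x)>0$ depend only on $T$. The \emph{nodes} $x$ and the monic polynomials $P$ range as follows:
\begin{itemize}
\item if $z$ is finite, then $x\in\{z\}\cup\cC$ and $\deg P=i$;
\item if $z=\infty$ and $i\ge1$, then $x\in\cC$ and $\deg P=i-1$;
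\item if $z=\infty$ and $i=0$, then the only node is $\infty$, and $P=1$.
\end{itemize}

Let $\xi_k=(G_k,\,G_k(1)/G_k(-1))\in C(X)\times[0,\infty]$; the second coordinate is omitted unless $X_0=\{\pm1\}$. The closure $\cK$ of $\{\xi_k\}$ is a compact metric space. We call its points \emph{states}.

Each ratio $G_k(x)/G_k(y)$, $x,y\in X$, extends to a continuous function $\cK\to[0,\infty]$. A state therefore divides $X$ into at most three \emph{layers}: two points are in the same layer if their ratio is finite and nonzero. The layers are ordered by the size of the ratios, and the top layer contains $Y$. A state is described by its ordered layers and a positive continuous function $g$ on $X$, which is defined up to a constant factor on each layer and gives the ratios within it. We call a state \emph{regular} if it has one layer, and \emph{singular} otherwise.

\begin{lemma}\label{ext}
The map $\xi_s\mapsto\xi_{ds+i}$ extends to a continuous map $\Phi_i:\cK\to\cK$. On regular states it is given by \eqref{Phi}.

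For $\xi\in\cK$, let $L_1\ge\dots\ge L_{d-1}$ be the layers of the points $T(c)$, $c\in\cC$, listed with multiplicity. Let $L_0$ be the top layer and $L_d$ the bottom layer. Label each $z\in X$ by the median of $L_i$, $L_{i+1}$ and the layer of $T(z)$. Then the layers of $\Phi_i\xi$ are the level sets of the label, in the same order.
\end{lemma}

\begin{proof}
We use Heine's formula \cite[Section 2.2]{Sz}: for positive weights $v$ on more than $j$ nodes,
\begin{equation}\label{heine}
\min_{P=x^j+\dots}\sum_xv(x)P(x)^2=\frac{\Delta_{j+1}}{\Delta_j},\qquad \Delta_j=\sum_{|F|=j}\ \prod_{x\in F}v(x)\prod_{\{x,y\}\subset F}(x-y)^2.
\end{equation}
Let $\xi_{s_n}\to\xi$. On each layer $L$ of $\xi$ we have $G_{s_n}=\epsilon_{L,n}(g+o(1))$, where the scale $\epsilon_{L,n}$ of a lower layer is negligible compared with that of a higher one. Apply \eqref{heine} to \eqref{Phi} at a fixed $z$. All terms of $\Delta_j$ are positive. So $\Delta_j$ is asymptotic to the product of the $j$ largest scales of the nodes, times a positive number determined by $g$ and the layers. Hence
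$$
(\Phi_iG_{s_n})(z)=\epsilon_{L,n}(\hat g(z)+o(1)),
$$
where $L$ is the label of $z$ and $\hat g(z)>0$ is determined by $g$ and the layers. Thus all ratios for $G_{ds_n+i}$ converge to limits that depend only on $\xi$. Since the ratios separate the points of the compact space $\cK$, the states $\xi_{ds_n+i}$ converge, and the lemma follows.
\end{proof}

In particular, $\Phi_i$ never increases the number of layers. A \emph{history} with digits $i_0,i_1,\dots$ is a sequence of states with $\eta_j=\Phi_{i_j}\eta_{j+1}$, $j\ge0$. Suppose that $k_n\to\alpha=\sum i_jd^j$ in $\bbZ_d$ and $\xi_{k_n}\to\eta_0$. Along a subsequence, all the limits
\begin{equation}\label{hist}
\eta_j=\lim_n\xi_{\lfloor k_n/d^j\rfloor}
\end{equation}
exist, and they form a history with the digits of $\alpha$. So every state begins some history.

\begin{lemma}\label{sing}
If a history begins with a singular state, then every $\eta_j$ has exactly two layers. The bottom layers $Z_j\subset X_0$ and the digits satisfy
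\begin{equation}\label{Z}
Z_j=X\cap T^{-1}(Z_{j+1}),\qquad i_j=\#\{c\in\cC:T(c)\notin Z_{j+1}\}.
\end{equation}
Moreover, $Z_j=Z_{j+2}$ and $i_j=i_{j+2}$ for all $j$.
\end{lemma}

\begin{proof}
The number of layers of $\eta_j$ is nondecreasing in $j$. Suppose it is the same for $\eta_j$ and $\eta_{j+1}$. Then every layer of $\eta_{j+1}$ occurs as a label. Hence $L_{i_j}$ is the top layer and $L_{i_j+1}$ is the bottom one. So the label of $z$ is the layer of $T(z)$, and no critical value lies in a middle layer.

Suppose that there are three layers for all large $j$, with middle layer $\{x_j\}$. Then $T$ permutes $X_0=\{\pm1\}$ and $T(x_j)=x_{j+1}$, and for large $j$ the cycle through $x_j$ contains no critical value. But $x_j=T^n(c)$ for some $c\in\cC$, where $T^n$ is an iterate. This forces $T(c)\in\{\pm1\}$, so $T(c)$ lies on that cycle, a contradiction.

Thus there are always two layers, and \eqref{Z} follows. Since $T^3=T$ on $\{\pm1\}$, we have $Z_j=X_0\cap T^{-3}(Z_{j+3})=X_0\cap T^{-1}(Z_{j+3})=Z_{j+2}$. Then \eqref{Z} gives $i_j=i_{j+2}$.
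\end{proof}

Let $\cK_Z$ be the set of singular states with bottom layer $Z$. These sets are disjoint and compact. This is clear if $X_0$ has at most one point. If $X_0=\{\pm1\}$, then, as no state has three layers, they are given by the closed conditions $G(1)/G(-1)=0$, $G(1)/G(-1)=\infty$ and $G(1)=G(-1)=0$.

\subsection{Strict contraction}
On regular states we use Hilbert's projective metric
$$
\varrho(G,G')=\osc_X\log(G/G').
$$
It is continuous, and its closed balls are compact sets of regular states. The maps \eqref{Phi} are monotone and homogeneous, so they do not increase $\varrho$.

\begin{lemma}\label{strict}
Let $G^{(0)}$ and $G'^{(0)}$ represent distinct regular states. For arbitrary digits $i_1,i_2,\dots$ put $G^{(n)}=\Phi_{i_n}G^{(n-1)}$ and $G'^{(n)}=\Phi_{i_n}G'^{(n-1)}$. Then $\varrho(G^{(n)},G'^{(n)})$ is not constant in $n$.
\end{lemma}

\begin{proof}
The minimum of $G^{(n)}/G'^{(n)}$ is nondecreasing in $n$, and the maximum is nonincreasing. If $\varrho$ is constant, they are constants $\lambda_-<\lambda_+$. They are attained on disjoint nonempty compact sets $A_n$ and $B_n$, respectively.

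Let $z\in A_n$, and let $P$ be the minimizer in \eqref{Phi} for $G^{(n-1)}$ at $z$. Then
$$
G^{(n)}(z)\ge\lambda_-\sum_xW(z,x)G'^{(n-1)}(T(x))P(x)^2\ge\lambda_-G'^{(n)}(z),
$$
with equality throughout. Hence
\begin{equation}\label{supp}
T(x)\in A_{n-1}\quad\text{for every node $x$ with }P(x)\ne0.
\end{equation}
The same holds for $B_n$, with the minimizer for $G'^{(n-1)}$. For finite $z$, both minimizers have two further properties, where $i=i_n$.

(a) $P(z)\ne0$. Indeed, $z$ is an extreme node, and the zeros of $P$ lie strictly between the extreme nodes.

(b) $P$ is nonzero at no fewer than $i$ critical points. Otherwise it is nonzero at no more than $i$ nodes. It then agrees on those nodes with a polynomial of degree less than $i$, which contradicts orthogonality.

By (a), \eqref{supp} and \eqref{grow}, the following holds.

(c) If $A_n$ contains a finite point of $Y$ for infinitely many $n$, then $\infty\in A_n$ for all $n$. The same is true for $B_n$.

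Since $A_n$ and $B_n$ are disjoint, we may assume by symmetry that $A_n\subset X_0\cup\{\infty\}$ for $n\ge n_0$. Let $n>n_0$ and $i=i_n$. Take any $z\in A_n$ and $z'\in B_n$, with minimizers $P$ and $P'$. By \eqref{supp}, $P$ and $P'$ cannot both be nonzero at a common node. We claim that $z'$ is finite and $P'(c_*)\ne0$.

Suppose that $z=\infty$, so that $z'$ is finite. If $i\ge1$, then by (b) the polynomial $P$, of degree $i-1$, would have $i$ zeros. So $i=0$ and $P'=1$.

Suppose that $z$ is finite. Since $T(c_*)\notin A_{n-1}$, we have $P(c_*)=0$, and so $i\ge1$. By (b), $P'$ vanishes at $i$ critical points other than $c_*$. Hence $\deg P'=i$, which means that $z'$ is finite, and $P'(c_*)\ne0$.

The claim shows that $\infty\notin B_n$ and $T(c_*)\in B_{n-1}$ for all $n>n_0$. This contradicts (c).
\end{proof}

\begin{lemma}\label{uniq}
Two histories $(\eta_j)$ and $(\eta_j')$ with the same digits coincide in each of the following cases:
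\begin{itemize}
\item[(i)] some compact set of regular states contains both $\eta_j$ and $\eta'_j$ for infinitely many $j$;
\item[(ii)] $\eta_0$ and $\eta_0'$ lie in the same set $\cK_Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) All states of both histories are regular. The distances $\varrho(\eta_j,\eta_j')$ are nondecreasing and bounded; let $\varrho_\infty$ be their limit. Choose $j_n\to\infty$ so that $\eta_{j_n}$ and $\eta'_{j_n}$ converge to regular states and each digit $i_{j_n-l}$, $l\ge1$, is eventually constant. Apply the maps with these limiting digits successively to the two limit states. By continuity, the distance stays equal to $\varrho_\infty$. Lemma \ref{strict} gives $\varrho_\infty=0$.

(ii) By Lemma \ref{sing}, the two histories have the same bottom layers $Z_j$. Let $g_j$ and $g_j'$ describe their states. Now let $\varrho$ be the sum of the oscillations of $\log(g_j/g_j')$ over the two layers. This is a continuous metric on each compact set $\cK_Z$.

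Call a node $x$ \emph{heavy} if $T(x)\notin Z_{j+1}$, and \emph{light} otherwise. By \eqref{Z}, the number of heavy nodes in \eqref{Phi} is $\deg P+1$ for $z\notin Z_j$, and $\deg P$ for $z\in Z_j$. Keeping the leading terms in \eqref{heine}, we get
$$
\frac1{g_j(z)}=\sum_{x\text{ heavy}}\frac{W'(z,x)}{g_{j+1}(T(x))}\quad(z\notin Z_j),\qquad
g_j(z)=\sum_{x\text{ light}}W'(z,x)g_{j+1}(T(x))\quad(z\in Z_j).
$$
The positive coefficients $W'$ depend only on $T$ and $Z_{j+1}$. Every sum of the first kind contains the node $c_*$. If some $Z_j$ has two points, then all $Z_j$ equal $\{\pm1\}$, and both sums of the second kind contain a critical point with $T(c)\in\{\pm1\}$.

A common node cannot carry both the maximum and the minimum of a nonconstant ratio $g_{j+1}/g'_{j+1}$ on a layer. So one step strictly decreases $\varrho$, unless $\varrho=0$. The limiting argument of (i), with even $j_n$, completes the proof.
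\end{proof}

\subsection{End of the proof}
Fix $\alpha=\sum i_jd^j\in\bbZ_d$. We show that $\xi_k$ has only one limit point as the integer $k\ge0$ tends to $\alpha$ in $\bbZ_d$ (the value $k=\alpha$ is allowed). Each limit point begins a history \eqref{hist}, so it suffices to check a condition of Lemma \ref{uniq}.

Let $\cK_0$ be the closure of the set consisting of $\xi_0$ and all $\xi_k$ for which the digits of $k$ in positions $0$ and $2$ differ. By Lemma \ref{sing}, $\cK_0$ consists of regular states. If $i_j\ne i_{j+2}$ for infinitely many $j$, then $\eta_j\in\cK_0$ for these $j$, and (i) applies.

Otherwise the digits of $\alpha$ are eventually $2$-periodic. Since the maps $\Phi_i$ are continuous, we may discard finitely many digits and assume that $i_j=i_{j+2}$ for all $j$. Put
$$
\Psi=\Phi_{i_0}\Phi_{i_1},\qquad \zeta_n=\Psi^n\xi_0,\qquad \cK_1=\cK_0\cup\bigcup_i\Phi_i\cK_0.
$$
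The set $\cK_1$ is a compact set of regular states, so its $\varrho$-diameter $M$ is finite.

Let $k\ne0$ be close to $\alpha$, and let $j$ be the first position at which the digits $j$ and $j+2$ of $k$ differ. Then $\xi_k\in\Psi^n\cK_1$ with $n=\lfloor j/2\rfloor$, and $n\to\infty$ as $k\to\alpha$. The value $k=0$ matters only if $\alpha=0$, and then $\xi_0=\zeta_n$ for all $n$. The same reasoning applies to $\lfloor k/d^{2l}\rfloor$, which also tends to $\alpha$. Hence every $\eta_{2l}$ in \eqref{hist} is a limit of states lying within distance $M$ of $\zeta_n$, along some sequence $n\to\infty$. There are two cases.

\emph{The sequence $\zeta_n$ has a regular limit point $\zeta$.} The distances $\varrho(\zeta_n,\zeta_{n+1})$ are nonincreasing, and $\varrho(\Psi^m\zeta,\Psi^{m+1}\zeta)$ equals their limit for every $m$. By Lemma \ref{strict}, $\Psi\zeta=\zeta$. So all $\zeta_n$, and with them all $\eta_{2l}$, stay in a fixed ball around $\zeta$, and (i) applies.

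\emph{All limit points of $\zeta_n$ are singular.} If $\zeta\in\cK_Z$ is a limit point, then so is $\Psi\zeta$. Being singular, $\Psi\zeta$ lies in the same $\cK_Z$, by Lemma \ref{sing}. Thus $\zeta_n$ cannot pass infinitely often between neighborhoods of different sets $\cK_Z$, and all its limit points lie in one of them. States at distance at most $M$ have the same ratios up to the factor $e^M$. So every $\eta_0$ lies in this same $\cK_Z$, and (ii) applies.

We have proved that $k\mapsto\xi_k$ extends continuously to $\bbZ_d$. By \eqref{mom}, $q_k$ and $p_k^2$ are continuous functions of $G_k|_Y$. Hence the coefficients extend to continuous functions $p,q$ on $\bbZ_d$. In particular, they are uniform limits of $d^n$-periodic sequences.

It remains to identify the hull, which is the quotient of $\bbZ_d$ by the closed group of common periods of $p$ and $q$. Since $p(0)=0$, each period is a zero of $p$. If the state at $\alpha$ is regular and $1\le i\le d-1$, then $p(d\alpha+i)^2=H_i/H_{i-1}>0$. By Lemma \ref{sing}, only finitely many $\alpha$ have a singular state. Also $p(d\alpha)\ge p(\alpha)/|\ell|$ by \eqref{prod}. So $p$ has at most countably many zeros. A countable compact group is finite, and $\bbZ_d$ has no torsion. The group of periods is therefore trivial. \qed

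\section{Concluding remarks}

\subsection{The form of Theorem \ref{main}}
For $\tilde J=xI$, $|x|<1$, the matrix $R_T\tilde J$ is a direct sum of $d\times d$ blocks whose eigenvalues are the roots of $T-x$. For $T=\rho(z^2-1)+1$ these are $\pm\sqrt{(x+\rho-1)/\rho}$. Their derivative in $x$ near $-1$ becomes arbitrarily large as $\rho\downarrow2$. So a single step need not be a contraction, and the constant $C$ cannot be omitted.

If $T$ has a critical value $\pm1$, then so does each iterate $T^n$. The roots of $T^n-x$ are then not Lipschitz functions of $x\in(-1,1)$. So the assumption $a>1$ is necessary in Theorem \ref{main}. We claim no rate of approximation in Theorem \ref{all} for non-expanding $T$.

\subsection{Other solutions of the Renormalization Equation}
The other solutions $J(\delta,\tilde J)$ of \eqref{RE} found in \cite{PVY} are indexed by signs $\delta_c=\pm1$, $c\in\cC$. They are defined as in Section 2, except that, when $\delta_c=1$, the number $\tilde t_s(T(c))$ in \eqref{w} is replaced by
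\begin{equation}\label{plus}
\tilde p_{s+1}^2\langle s+1|(T(c)-\tilde J_{\ge s+1})^{-1}|s+1\rangle.
\end{equation}
Section 6.2 of \cite{PVY} makes two conjectures. The first is that all these solutions are contractions once $a(T)$ exceeds an absolute constant. The second concerns an expanding $T$ and any factorization $T'=A_1A_2$. Let $\sigma^{(j)}$ be the positive eigenmeasure of the Ruelle operator $f\mapsto\sum_{T(x)=y}f(x)/A_j(x)^2$. The conjecture is that the two-sided matrix with left half $J(\sigma^{(1)})$, right half $J(\sigma^{(2)})$ and $p_0=0$ is limit periodic. The choice of the branch turns out to be essential.

\begin{proposition}
For every $a>1$ there is a polynomial with $a(T)=a$ for which both conjectured conclusions fail.
\end{proposition}

\begin{proof}
Let $d=2r+1$ be large, and let $\mathcal T_d$ be the Chebyshev polynomial. Put $T(z)=a\mathcal T_d(\lambda z)$, where $\lambda$ is the largest root of $a\mathcal T_d=1$. Then $T$ is admissible and $T(\pm1)=\pm1$. Its critical points are $\lambda^{-1}\cos(j\pi/d)$, $1\le j\le 2r$, and at them $|T(c)|=a$ and $|T''(c)|=a\lambda^2d^2/(1-\lambda^2c^2)$.

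Take $\delta_c=\operatorname{sign}c$, and write $\epsilon=\tilde p_{s+1}>0$. Up to factors depending only on $a$, we have $w(c)\asymp d/|T''(c)|$ for $c<0$ and $w(c)\asymp\epsilon^2d/|T''(c)|$ for $c>0$. By \eqref{H} and \eqref{heine}, now with constants depending on $T$, $H_i\asymp1$ for $i\le r$ and $H_i\asymp\epsilon^2$ for $r<i<d$. With \eqref{prod}, this gives
\begin{equation}\label{cx1}
p_{ds+r+1}\asymp\epsilon,\qquad p_{ds+i}\asymp1\quad(1\le i\le d,\ i\ne r+1).
\end{equation}

Let $\epsilon\to0$; constants $C$ below depend only on $a$. Testing \eqref{H} with the monic Chebyshev polynomial of $[-1,0]$ gives $H_r\le C16^{-r}+O(\epsilon^2)$. By \eqref{heine},
$$
H_{r+1}=(1+o(1))\sum_{c>0}w(c)\prod_{c'<0}(c-c')^2\ge\frac{\epsilon^2}{Cd^3}.
$$
Here we kept only the largest $c$, for which $\prod_{c'<0}(c-c')\ge\cos^r(\pi/d)\ge1/2$. Fix $d$ so large that these bounds give, uniformly in $\tilde J$,
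\begin{equation}\label{cx2}
p_{ds+r+1}=(H_{r+1}/H_r)^{1/2}\ge3\epsilon\qquad\text{for }\epsilon\le\epsilon_0(T).
\end{equation}
Compare $\tilde J=\epsilon(S+S^*)$ with $\epsilon'(S+S^*)$ and let $\epsilon'\to0$. By \eqref{cx1} and \eqref{cx2}, $J(\delta,\cdot)$ is not a contraction.

Now let $A_2=\prod_{c>0}(z-c)$ and $\sigma=\sigma^{(2)}$, with eigenvalue $\rho$. We repeat the proof of Lemma \ref{pull}, using the identity
$$
\sum_{T(x)=y}\frac1{A_2(x)(z-x)}=\frac{A_1(z)}{T(z)-y}.
$$
For the measure $\sigma$ it gives
$$
\pi_{ds+r}=\ell^{-s}A_2\,\pi_s\circ T,\qquad \psi_{ds+r}=\rho^{-1}\ell^{-s}A_1\,\psi_s\circ T,\qquad h_{ds+r}=\frac d\rho\,\ell^{-2s}h_s.
$$
So, with all sites shifted by $r$, we again have \eqref{prod} and $D=T'/(d\ell)$. Evaluate the shifted relation \eqref{three} for $\pi$ at $c<0$ and for $\psi$ at $c>0$. Since $(\psi_{s+1}/\psi_s)(T(c))$ equals \eqref{plus} for $\tilde J=J(\sigma)$, we obtain the weights of the branch $\delta$.

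Thus \eqref{cx1} and \eqref{cx2} apply to $J(\sigma)$, with the index $ds+r+1$ moved to $d(s+1)$. Hence there is $\epsilon_1>0$ such that, for all $k\ge1$,
$$
p_k\ge\epsilon_1\quad\text{if }d\nmid k,\qquad p_{dk}\ge\min\{3p_k,\epsilon_1\}.
$$
It follows that $\inf_{k\ge1}p_k>0$. But a two-sided almost periodic matrix with $p_0=0$ has $\inf_{k\ge1}p_k=0$. So the matrix in the second conjecture is not even almost periodic.
\end{proof}

\end{document}
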